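\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[OT2,T1]{fontenc}
\usepackage{hyperref}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{rmks}[thm]{Remarks}
\numberwithin{equation}{section}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Li}{Li}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
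\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ty}{\mathfrak{c}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{The Hasse principle for quadratic twists of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study rational points on the quadratic twists of a fixed K3 surface over $\Q$. The surfaces we consider carry a pencil of curves $w^2=\text{quartic}$ with $24$ nodal fibres; they include the general K3 double cover of $\Pp^1\times\Pp^1$. Assuming the Birch and Swinnerton-Dyer conjecture and the generalized Riemann hypothesis, we prove that for \emph{every} such surface the Hasse principle holds for $100\%$ of its quadratic twists, and also for $100\%$ of its twists by primes. For these twists this gives the existence of rational points predicted by Skorobogatov's conjecture. We use neither Schinzel's hypothesis nor rational $2$-torsion. The main point is that the reciprocals of the orders of the $2$-Selmer groups of the fibres have divergent sum.
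\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Skorobogatov and Zarhin \cite{SZ} proved that the Brauer group of a K3 surface over a number field is finite modulo constants. By Orr and Skorobogatov \cite{OS} its order stays bounded as the surface runs through the forms of a fixed one, and Valloni \cite{V1} gave an algorithm that lists the possible Galois-invariant geometric Brauer groups when there is complex multiplication by a maximal order. Bounds of this kind serve to compute the Brauer--Manin obstruction \cite{KT}. They leave open whether a surface without obstruction has a rational point. Our aim is to answer this question for almost all quadratic twists of each of the following surfaces.

\begin{defi}\label{def pencil}
Let $e\in\{0,1,2\}$, write $u=(u_0,u_1)$, and let
$$F(u;x_0,x_1)=\sum_{i=0}^4 a_i(u)\,x_0^{4-i}x_1^i,$$
where $a_i\in\Z[u_0,u_1]$ is a form of degree $4+e(i-2)$. The discriminant $\Delta(u)$ of this quartic is a form of degree $24$. We call $F$ a \emph{nodal pencil} if $\Delta$ has $24$ distinct zeros in $\Pp^1(\overline{\Q})$. For a squarefree integer $d$ we denote by $X^d$ the double cover
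$$dw^2=F(u;x_0,x_1)$$
of the $e$-th Hirzebruch surface.
\end{defi}
The surfaces $X^d$ are smooth K3 surfaces, all isomorphic over $\overline{\Q}$. The coordinate $u$ defines a genus one fibration $X^d\to\Pp^1$ with $24$ nodal fibres.

\subsection{Examples of nodal pencils}
For each $e$, being nodal is a non-empty Zariski open condition on $F$. When $e=0$ we obtain double covers of $\Pp^1\times\Pp^1$ branched along a curve of bidegree $(4,4)$, and when $e=1$ double planes branched along a sextic with one node. Both families have $18$ moduli, the largest possible number for K3 surfaces with a genus one fibration, and their very general member has Picard rank $2$. In all cases the monodromy group of the $2$-torsion of the Jacobian fibration is the whole of $S_3$.

\subsection{Rational points and our results}
The guiding problem is the following \cite{Sk}.
\begin{conj}[Skorobogatov]\label{conj}
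If $X$ is a K3 surface over a number field $k$, then $X(k)$ is dense in $X(\A_k)^{\Br}$. In particular, $X(k)\neq\emptyset$ as soon as $X(\A_k)^{\Br}\neq\emptyset$.
\end{conj}
What is known about its second assertion comes from Swinnerton-Dyer's method. Assuming the finiteness of Tate--Shafarevich groups and Schinzel's hypothesis, the method applies to pencils of genus one curves whose Jacobian has rational $2$-torsion, see \cite{CSS,Wi}. For many Kummer surfaces Schinzel's hypothesis is not needed, see the work of Harpaz and Skorobogatov \cite{HS}, Harpaz \cite{Ha} and Morgan \cite{Mo}. Recently, Colliot-Th\'el\`ene and Skorobogatov \cite{CS} used the announced proof of the Birch and Swinnerton-Dyer conjecture in Selmer corank at most one \cite{OA} to obtain unconditional results over $\Q$, for Kummer surfaces of product type and for pencils with full rational $2$-torsion whose singular fibres lie over rational points. Over global fields of characteristic two, the analogue of the first assertion is false \cite{V2}.

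In these arguments the composition factors of the $2$-torsion are constant in the family, and this is what allows one to control Selmer groups. For a nodal pencil the $2$-Selmer groups involve the class groups of a varying family of non-Galois cubic fields, and the method does not apply, even under Schinzel's hypothesis. We work instead under two standard conjectures.
\begin{itemize}
\item[(BSD)] For every elliptic curve over $\Q$, the Tate--Shafarevich group is finite, the rank equals the order of vanishing of the $L$-function at $1$, and the leading coefficient is given by the Birch and Swinnerton-Dyer formula.
\item[(GRH)] The Riemann hypothesis holds for Dedekind zeta functions and for the $L$-functions of elliptic curves over $\Q$.
\end{itemize}
Call a squarefree integer $d$ \emph{exceptional} if $X^d(\A_\Q)\neq\emptyset$, but no smooth fibre of $X^d\to\Pp^1$ has infinitely many rational points. Every twist that violates the Hasse principle is exceptional. Our main result is the next theorem.

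\begin{thm}\label{main}
Assume \textup{(BSD)} and \textup{(GRH)}, and let $F$ be any nodal pencil.
\begin{enumerate}
\item The number of exceptional squarefree $d$ with $|d|\le R$ is $o(R)$.
\item For every fixed squarefree $m$, the number of primes $q\le R$ such that $mq$ is exceptional is $O\big(R/(\log R)^{12/5}\big)$.
\end{enumerate}
If $e=0$, the same bounds hold for the twists such that $X^d(\A_\Q)\neq\emptyset$ but $X^d(\Q)$ is not Zariski dense.
\end{thm}

\begin{cor}\label{density}
Under the same assumptions, the set of $d$ with $X^d(\Q)\neq\emptyset$ has a natural density among the squarefree integers. It is a positive rational number, equal to the density of the everywhere locally soluble twists.
\end{cor}

\begin{rmks}\leavevmode
\begin{enumerate}
\item No finite set of fibres can account for Corollary \ref{density}: the everywhere locally soluble twists of a curve $w^2=f(x)$, with $f$ an irreducible quartic, have density zero. The Hasse principle within that set of twists is studied by Bartel and Morgan \cite{BM}.
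\item The theorem falls short of Conjecture \ref{conj}. It does not decide any prescribed twist, and it says nothing about weak approximation. It is also conditional: we use (BSD) for curves whose rank may exceed one, which is not covered by \cite{OA}, and (GRH) goes beyond the case of Dirichlet $L$-functions announced by Alp\"oge (see \cite{Liu}).
\end{enumerate}
\end{rmks}

\subsection{Strategy of the proof}
We do not try to make any Selmer group small. Fix a fibre $C_u$, with Jacobian $E_u$, and twist it by a prime $q$. As $q$ varies, the Cassels--Tate pairing on the $2$-Selmer group behaves like a random alternating form. This phenomenon was found by Smith \cite{Sm} and Harpaz \cite{Ha}, and the version closest to ours is Morgan's \cite{Mo}. It follows that the twisted fibre acquires a rational point for a proportion of the primes which is, roughly, at least $1/|\Sel_2(E_u)|$. Fibres with different $2$-division fields behave independently. Thus we need
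\begin{equation}\tag{*}
\sum_u \frac{1}{|\Sel_2(E_u)|}=\infty .
\end{equation}

This is where the K3 condition enters. There are about $H^2$ fibres of height about $H$. If $\Delta$ had degree $12\chi$, their real periods would be about $H^{-\chi}$, and the Birch and Swinnerton-Dyer formula would bound $|\Sha(E_u)|$ by about $H^{\chi}$. For a K3 surface $\chi=2$, so the resulting lower bound for (*) is exactly on the edge of divergence, and logarithms decide. We show that $|\Sel_2(E_u)|\ll H^2(\log H)^{-0.48}$ for a positive proportion of the fibres. Bounding $\Sha$ through the analytic formula is an old idea, see Goldfeld and Szpiro \cite{GS}, and Shankar and Tsimerman \cite{ST} used it to bound torsion in class groups.

In Section \ref{section fibres} we collect the facts we need on the fibres. Section \ref{section CT} deals with the prime twists of one curve, and Section \ref{section selmer} proves a quantitative form of (*). In Section \ref{section counting} we conclude with two second moment arguments, one for the largest prime factor of $d$ and one for the remaining ones.

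\subsection*{Notation}
\begin{itemize}
\item We assume (BSD) and (GRH) from now on. Implied constants may depend on $F$.
\item $G_k$ is the absolute Galois group of $k$, and $\Ex(\varphi)$ is the mean of a continuous function $\varphi$ on $G_\Q$ for the Haar probability measure.
\item $\nu(n)$ is the number of prime factors of $n$. For $u\in\Z^2$ we put $|u|=\max|u_i|$, and $u$ is \emph{primitive} if its coordinates are coprime.
\item $E^d$ is the quadratic twist of an elliptic curve $E$ by $d$. We identify $E^d[2]$ with $E[2]$, and $\mu_2$ with $\F_2$. The Weil pairing on $E[2]$ is denoted by $e_2$.
\item The \emph{Kummer image} of $E$ at a place $v$ is the image of $E(\Q_v)/2$ in $\Ho^1(\Q_v,E[2])$.
\end{itemize}

\section{Nodal pencils and their fibres}\label{section fibres}
We first recall three local facts, see \cite[\S2]{MR} or \cite[\S2]{Mo}. Kummer images are isotropic for the cup product. At an odd prime of good reduction, or of type $\mathrm{I}_n$ with $n$ odd, the Kummer image is the group of unramified classes. At an odd prime of good reduction, the Kummer image of a ramified quadratic twist contains no non-zero unramified class.

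Fix a nodal pencil $F$. The classical invariants $I(u)$ and $J(u)$ of the quartic $f_u=F(u;\cdot\,,\cdot)$ are forms of degree $8$ and $12$, with $27\Delta=4I^3-J^2$. For a primitive $u$ with $\Delta(u)\neq0$ we put
$$C_u^d\colon dw^2=f_u(x_0,x_1),\qquad E_u\colon y^2=x^3-27I(u)x-27J(u),$$
and we write $M_u=E_u[2]$ and $K_u=\Q(M_u)$. The roots of $f_u$ form a torsor under $M_u$. If $\alpha_u\in\Ho^1(\Q,M_u)$ is its class, then $C^d_u$ is the $2$-covering of $E_u^d$ given by $\alpha_u$, for every $d$.

A prime $p\nmid 6\Delta(u)$ is \emph{inert for $u$} if $\Frob_p$ has order $3$ on $M_u$. This depends only on $u$ modulo $p$, and it implies that $\Ho^1(\Q_p,M_u)=0$.

\begin{lemma}\label{lemma S}
There is a finite set of places $S\supset\{2,3,\infty\}$ such that the following hold for every prime $p\notin S$ and every primitive $u$ with $\Delta(u)\ne0$.
\begin{enumerate}
\item The curve $E_u$ has reduction of type $\mathrm{I}_n$ at $p$, with $n=v_p(\Delta(u))$.
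\item The prime $p$ is inert for at least a quarter of the non-zero vectors modulo $p$.
\item $C^d_u(\Q_p)\neq\emptyset$ if $p\nmid d$, and $X^d(\Q_p)\neq\emptyset$ for every $d$.
\item On the non-zero vectors modulo $p$, the mean $A_p$ of $a_p(E_u)$ satisfies $|A_p|\le24$, and the mean of $a_p(E_u)^2$ is $p+O(\sqrt p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We take $p$ large, so that $\Delta$ has $24$ distinct zeros modulo $p$. Then $I$ and $J$ have no common zero modulo $p$. The given equation of $E_u$ has $c_4=6^4I(u)$ and discriminant $2^43^{12}\Delta(u)$, and (1) follows.

If the cubic $x^3-27Ix-27J$ had a root over $\overline{\F}_p(\Pp^1)$, this would be given by a form $\theta$ of degree $4$, and $(3\theta^2-27I)^2$ would divide $\Delta$. As $\Delta$ is not a square either, the cubic has geometric Galois group $S_3$. Its splitting field has bounded genus, so by the Chebotarev theorem over $\F_p$ the proportion in (2) is $1/3+O(p^{-1/2})$.

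Since the zeros of $\Delta$ are simple, the reduction of $f_u$ is not a singular point of the discriminant hypersurface, and so it has at least two simple roots. For $p\nmid d$ the reduction of $C_u^d$ is therefore geometrically integral, and it has a smooth $\F_p$-point, which lifts. If moreover we choose $u$ such that $p$ is inert for it, then $f_u$ has a root over $\Q_p$, which gives a $\Q_p$-point on every $X^d$. This proves (3).

The equation of $E_u$ defines a smooth K3 surface $\mathcal{E}$ over $\F_p$, and $(p+1)A_p=(p+1)^2-|\mathcal{E}(\F_p)|$. The bound for $A_p$ follows from the Weil conjectures. The estimate for the second moment holds for every elliptic surface with non-constant $j$-invariant, by Michel \cite{Mi}.
\end{proof}

We fix such a set $S$. The \emph{type} of $d$ is its image $\ty$ in $\prod_{v\in S}\Q_v^\times/\Q_v^{\times2}$. By the lemma, whether $X^d(\A_\Q)\ne\emptyset$ depends only on the type of $d$; when this holds we call the type \emph{soluble}.

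\begin{defi}
Let $u$ be primitive with $\Delta(u)\ne0$.
\begin{itemize}
\item $N(u)$ is the product of the primes $p\notin S$ that divide $\Delta(u)$;
\item $D(u)$ is the product of the primes $p\notin S$ such that $v_p(\Delta(u))$ is odd;
\item $U_u\subset\Ho^1(\Q,M_u)$ is the group of classes unramified outside $S\cup\{p\colon p^2\mid\Delta(u)\}$, and $s(u)\coloneqq|U_u|$;
\item $u$ is \emph{general} if $\Gal(K_u/\Q)\cong S_3$ and $\alpha_u\neq0$.
\end{itemize}
\end{defi}

\begin{lemma}\label{lemma general}
All but $O(H^{3/2}\log H)$ primitive vectors with $|u|\le H$ are general. If $u$ is general, then $s(u)\ll_\epsilon|u|^\epsilon D(u)^{1/2}$. In particular $s(u)\ll|u|^{13}$.
\end{lemma}
\begin{proof}
As in Lemma \ref{lemma S}, the generic cubic has group $S_3$. Moreover the branch curve $B=\{F=0\}$, which is linearly equivalent to twice the anticanonical divisor, contains no section $\Lambda$ of the ruling. Otherwise $\Delta$ would be divisible by the square of a form of degree $\Lambda\cdot(B-\Lambda)=\Lambda^2+4>0$. Hence the vectors that are not general lie in a thin set, and the first claim follows from Cohen's bound \cite[\S3.4]{Se2}.

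Let $k$ be a cubic subfield of $K_u$. The usual embedding $\Ho^1(\Q,M_u)\subset k^\times/k^{\times2}$ gives
\begin{equation}\label{class group}
s(u)\ll 2^{3\nu(N(u))}\,|\Cl(k)[2]|.
\end{equation}
By the theory of the Tate curve, the discriminant of $k$ is $O(D(u))$. We conclude with the bound $|\Cl(k)|\ll_\epsilon|\mathrm{disc}\,k|^{1/2+\epsilon}$.
\end{proof}

\begin{defi}
Let $\ty$ be a soluble type. A \emph{$\ty$-family} is a finite set $\U$ of general vectors such that
\begin{enumerate}
\item $C_u^d(\Q_v)\neq\emptyset$ for all $u\in\U$, all $v\in S$ and all $d$ of type $\ty$;
\item $D(u)>1$ for all $u\in\U$, and both $D$ and $N$ are injective on $\U$.
\end{enumerate}
Its \emph{weight} is $W(\U)\coloneqq\sum_{u\in\U}1/s(u)$.
\end{defi}
If $u\neq u'$ belong to a $\ty$-family, then $K_u$ and $K_{u'}$ have different quadratic subfields, so that $K_u\cap K_{u'}=\Q$.

\section{The Cassels--Tate pairing of a prime twist}\label{section CT}
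In this section $E/\Q$ is an elliptic curve, $M=E[2]$, and we assume that $K=\Q(M)$ has Galois group $S_3$. We fix a non-zero $\alpha\in\Ho^1(\Q,M)$ and a finite set of places $\Sigma$ containing $2$, $\infty$ and the primes of bad reduction. Implied constants are absolute.

\subsection{Selmer groups}
Let $L_\Sigma$ be the field generated by $\sqrt{-1}$ and by the square roots of the primes in $\Sigma$. The \emph{class} of $\sigma\in G_\Q$ is its image $c$ in $\Gal(L_\Sigma/\Q)$, and the class of a prime $q\notin\Sigma$ is that of its Frobenius elements. The class determines the sign of $\sigma$ in $S_3$. By quadratic reciprocity it also determines the image of $q$ in $\Q_v^\times/\Q_v^{\times2}$ for all $v\in\Sigma$.

We can therefore define $V_c\subset\Ho^1(\Q,M)$ as the finite group of classes which are unramified outside $\Sigma$ and lie in the Kummer image of $E^q$ at every $v\in\Sigma$, where $q$ is any prime of class $c$. For $\sigma$ of class $c$, evaluation of cocycles gives a linear map
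$$\lambda_\sigma\colon V_c\to M/(\sigma-1)M,$$
and we put $V_\sigma\coloneqq\ker\lambda_\sigma$. We call $\sigma$ \emph{regular} if it has order $3$ on $M$, or if it has order $2$ on $M$ and $\lambda_\sigma\neq0$. The next lemma is an instance of the method of Mazur and Rubin \cite{MR}.

\begin{lemma}\label{lemma selmer}
If $q\notin\Sigma$ has a regular Frobenius element $\sigma$, then $\Sel_2(E^q)=V_\sigma$.
\end{lemma}
\begin{proof}
The groups $V_c$ and $\Sel_2(E^q)$ are defined by the same local conditions away from $q$. If $\sigma$ has order $3$, then $\Ho^1(\Q_q,M)=0$ and we are done. Otherwise $\Ho^1(\Q_q,M)$ has dimension $2$. Let $V'$ be the group obtained by dropping the condition at $q$. By global reciprocity its image in $\Ho^1(\Q_q,M)$ is isotropic, and since $\lambda_\sigma\neq0$ it contains the unramified line. Hence $V'=V_c$. We conclude because the Kummer image of $E^q$ at $q$ meets the unramified line trivially.
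\end{proof}

\subsection{Variation of the pairing}
Fix a class $c$, and represent each element of $V_c$ by a cocycle. These cocycles factor through a Galois extension $L_c\supset KL_\Sigma$ of $\Q$, unramified outside $\Sigma$, which is abelian of exponent $2$ over $K$ and has degree at most $6\cdot2^{|\Sigma|}|V_c|^2$.

For $\xi,\eta\in V_c$ the class of $\xi\cup\eta$ in $\Ho^2(\Q,\F_2)$ is locally trivial, hence trivial. Choose a cochain $\gamma=\gamma_{\xi,\eta}\colon G_\Q\to\F_2$ with $d\gamma=\xi\cup\eta$. It defines a homomorphism from $G_\Q$ to a central extension of $\Gal(L_c/\Q)$ by $\F_2$. After adding to $\gamma$ finitely many quadratic characters of odd prime conductor, we can assume that it factors through a Galois extension of $\Q$ which is unramified outside $\Sigma$ and has degree at most $2$ over $L_c$. If $\sigma$ has class $c$ and $\xi,\eta\in V_\sigma$, we put
$$\theta_\sigma(\xi,\eta)\coloneqq\gamma(\sigma)+e_2(P,\eta(\sigma)),\qquad\text{where }(\sigma-1)P=\xi(\sigma).$$
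This does not depend on the choice of $P\in M$, since $M^\sigma$ is orthogonal to $(\sigma-1)M$.

Let $\langle\,,\rangle_q$ be the Cassels--Tate pairing on $\Sel_2(E^q)$, with values in $\F_2$. For Frobenius elements of order $3$ the next formula is essentially Morgan's \cite[\S3]{Mo}. We also need elements of order $2$, so we give the proof.

\begin{lemma}\label{lemma CT}
Let $\xi,\eta\in V_c$. Let $q\notin\Sigma$ be a prime of class $c$, with a regular Frobenius element $\sigma$ such that $\xi,\eta\in V_\sigma$. Then
$\langle\xi,\eta\rangle_q+\theta_\sigma(\xi,\eta)$
does not depend on the pair $(q,\sigma)$.
\end{lemma}
\begin{proof}
If one such prime exists then infinitely many do, so it suffices to compare $(q,\sigma)$ and $(q',\sigma')$ with $q\neq q'$. Put $A=E^{q'}$. We recall the definition of the pairing from \cite[\S12.2]{PS}. Choose a cochain $\tilde\xi$ with values in $A[4]$ such that $2\tilde\xi=\xi$, and a $2$-cochain $\varepsilon$ with values in $\overline{\Q}^\times$ such that $d\varepsilon=d\tilde\xi\cup\eta$. For each place $v$ choose $Q_v\in A(\overline{\Q}_v)$ with $d(2Q_v)=\xi$ on $G_{\Q_v}$, and put $\rho_v=dQ_v$. Then
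$$\langle\xi,\eta\rangle_{q'}=\sum_v\mathrm{inv}_v\big((\tilde\xi-\rho_v)\cup\eta-\varepsilon\big).$$

Let $\chi\colon G_\Q\to\F_2$ be the character of $\Q(\sqrt{qq'})$. It is trivial at the places of $\Sigma$ and ramified exactly at $q$ and $q'$. We regard $E^q(\overline\Q)$ as $A(\overline\Q)$ with the Galois action multiplied by $(-1)^\chi$. For this action the coboundary of $\tilde\xi$ is $d\tilde\xi+\chi\cup\xi$. We may thus compute $\langle\xi,\eta\rangle_q$ with the same $\tilde\xi$, with $\varepsilon+\chi\cup\gamma$ in place of $\varepsilon$, and with suitable local cocycles $\rho_v^\chi$. This gives
$$\langle\xi,\eta\rangle_q+\langle\xi,\eta\rangle_{q'}=\sum_v\mathrm{inv}_v\big((\rho_v-\rho_v^\chi)\cup\eta+\chi\cup\gamma\big).$$

At $v\in\Sigma$ we take $\rho_v^\chi=\rho_v$, and the term is zero. At $v\notin\Sigma\cup\{q,q'\}$ all the cochains in the term are unramified, so it is zero again. At $v=q$ we have $\xi=dP$ with $P\in M$. For both curves we take the same $Q_v$ with $2Q_v=P$, and then $\rho_v-\rho_v^\chi=\chi\cup P$. The term becomes
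$$\mathrm{inv}_q\big(\chi\cup(P\cup\eta+\gamma)\big).$$
Here $P\cup\eta+\gamma$ is an unramified character of $G_{\Q_q}$ whose value at $\sigma$ is $\theta_\sigma(\xi,\eta)$. Since $\chi$ is ramified, the term equals $\theta_\sigma(\xi,\eta)$. In the same way the term at $q'$ equals $\theta_{\sigma'}(\xi,\eta)$.
\end{proof}

\subsection{Detecting rational points}
We say that a function $G_\Q\to\R$ has \emph{complexity at most $B$} if it is a sum of at most $B$ functions, each of which is bounded by $B$ in absolute value and factors through a Galois extension of degree at most $B$, unramified outside $\Sigma$. If $\varphi$ is a class function of complexity at most $B$, the effective Chebotarev theorem under (GRH) \cite[Th\'eor\`eme 4 and Proposition 6]{Se1} gives, for $Y\ge2$,
\begin{equation}\label{chebotarev}
\sum_{q\le Y,\ q\notin\Sigma}\varphi(\Frob_q)=\Ex(\varphi)\Li(Y)+O\Big(B^3\sqrt Y\Big(\log BY+\sum_{p\in\Sigma}\log p\Big)\Big).
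\end{equation}

\begin{prop}\label{prop phi}
Let $s\geq1$ and let $\cC$ be a set of classes. Suppose that for every $c\in\cC$ we have $\alpha\in V_c$ and $|V_c|\le s$, and that $E^q$ has root number $-1$ for all primes $q$ of class $c$. Then there is a class function $\varphi$ on $G_\Q$, vanishing on the elements whose class is not in $\cC$, with the following properties.
\begin{enumerate}
\item If $q\notin\Sigma$ and $\varphi(\Frob_q)>0$, the $2$-covering of $E^q$ given by $\alpha$ has infinitely many rational points.
\item $\varphi$ factors through a Galois extension $\Omega\supset KL_\Sigma$ of $\Q$ of $2$-power degree over $K$.
\item If a finite Galois extension $\Omega'/\Q$ contains $L_\Sigma$ but not $K$, then the mean of $\varphi$ on any coset of $G_{\Omega'}$ is the value of $\one_\cC$ on that coset.
\item $\Ex(\varphi^2)\ll s$, and $\varphi$ has complexity at most $(2^{|\Sigma|}s)^{O(1)}$.
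\end{enumerate}
\end{prop}

\begin{proof}
Let $\Omega$ be generated by $KL_\Sigma$, the fields $L_c$ and the fields of all the cochains $\gamma_{\xi,\eta}$, for $c\in\cC$. Put $G=\Gal(\Omega/\Q)$, let $\Gamma$ be the normal subgroup generated by the elements of order $3$, and let $\Gamma_0=\Gamma\cap\Gal(\Omega/K)$. The group $\Gamma$ fixes $L_\Sigma$, and its image in $S_3$ is $A_3$. Fix $c\in\cC$.

\smallskip\noindent\textbf{Claim 1:} evaluation of cocycles gives a surjection $\Gamma_0\to\Hom(V_c,M)$.

The image of $\Gal(\Omega/K)$ is an $S_3$-submodule of $\Hom(V_c,M)$. Since $M$ is absolutely simple, a proper submodule is killed by evaluation at some $\xi\neq0$. Such a $\xi$ would come from $\Ho^1(S_3,M)=0$. Hence $\Gal(\Omega/K)$ surjects. If $g\in G$ has order $3$ and $\tau\in\Gal(\Omega/K)$, the commutator $[g,\tau]$ lies in $\Gamma_0$, and its image is that of $\tau$ multiplied by $g-1$. As $g-1$ is bijective on $M$, the claim follows.

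\smallskip
For a subspace $V\subset V_c$ containing $\alpha$, let $Z_V$ be the set of regular $\sigma$ of class $c$ with $V_\sigma=V$. We call the non-empty sets $Z_V$ \emph{strata}. By Lemma \ref{lemma selmer} and the assumption on root numbers, $\dim V_\sigma$ is odd for every regular $\sigma$ of class $c$. Consider a coset of $\Gamma$ of class $c$.
\begin{itemize}
\item If $c$ has even sign, there is one stratum, with $V=V_c$, and it occupies two thirds of the coset.
\item If $c$ has odd sign, Claim 1 shows that $\lambda_\sigma$ is uniformly distributed in $\Hom(V_c,\F_2)$ on the coset. As $V_c\ne0$, regular elements exist, so $\dim V_c$ is even. The strata correspond to the hyperplanes containing $\alpha$, and together they occupy a proportion $1/2-1/|V_c|\ge1/4$ of the coset.
\end{itemize}
In both cases the odd number $n=\dim V$ is the same for all the strata of class $c$.

By Lemma \ref{lemma CT}, on each stratum there are constants $b(\xi,\eta)$ such that
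$$B_\sigma(\xi,\eta)\coloneqq b(\xi,\eta)+\theta_\sigma(\xi,\eta)\qquad(\xi,\eta\in V)$$
equals $\langle\xi,\eta\rangle_q$ whenever $\sigma\in Z_V$ is a Frobenius element at $q\notin\Sigma$. Every element of $G$ is such a Frobenius element, so $B_\sigma$ is always an alternating form on $V$.

\smallskip\noindent\textbf{Claim 2:} on the intersection of $Z_V$ with a coset of $\Gamma$, the form $B_\sigma$ is uniformly distributed among the alternating forms on $V$.

Let $\tau=[\tau_1,\tau_2]$ with $\tau_i\in\Gamma_0$. Then $\tau$ fixes $L_c$, so right multiplication by $\tau$ preserves the intersection. From $d\gamma=\xi\cup\eta$ we get
$$B_{\sigma\tau}(\xi,\eta)-B_\sigma(\xi,\eta)=\gamma(\tau)=e_2(\xi(\tau_1),\eta(\tau_2))+e_2(\xi(\tau_2),\eta(\tau_1)).$$
Let $P_1,P_2$ be a basis of $M$ and let $l_1,l_2$ be linear forms on $V_c$. By Claim 1 we can choose $\tau_i$ with $\xi(\tau_i)=l_i(\xi)P_i$ for all $\xi$. The right-hand side is then $l_1(\xi)l_2(\eta)+l_2(\xi)l_1(\eta)$. These forms span all the alternating forms, which proves the claim.

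\smallskip
Define a function $h$ on $G$ by
$$h(\sigma)\coloneqq\tfrac13\big(4-|\rad B_\sigma/\langle\alpha\rangle|\big)$$
if $\sigma$ lies in a stratum and $\alpha$ lies in the radical $\rad B_\sigma$, and by $h(\sigma)\coloneqq0$ otherwise. The radical has odd dimension, so $h(\sigma)>0$ only if $\rad B_\sigma=\langle\alpha\rangle$.

A random alternating form on $V$ has $\alpha$ in its radical with probability $2^{1-n}$, and in this case it induces a random alternating form on $V/\langle\alpha\rangle$, of dimension $k=n-1$. A given line lies in the radical of the latter with probability $2^{1-k}$, and a given plane with probability $2^{3-2k}$. Counting vectors and pairs of vectors, we see that the order of this radical has mean at most $3$ and second moment at most $1+6+8=15$. Therefore the mean $\mu_c$ of $h$ on a coset of $\Gamma$ of class $c$ depends only on $c$ and satisfies $\mu_c\ge2^{1-n}/12$, while the mean of $h^2$ on the coset is at most $4\cdot2^{1-n}$.

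Let $\varphi_0$ be equal to $h/\mu_c$ on the elements of class $c\in\cC$ and to $0$ elsewhere, and let $\varphi$ be the average of its conjugates. Then (2) holds, and $\Ex(\varphi^2)\le\Ex(\varphi_0^2)\ll s$.

To prove (3), note that the image of $G_{\Omega'}$ in $G$ is normal and has non-trivial image in $S_3$. Its order is thus divisible by $3$. The Sylow $3$-subgroups of $G$ have order $3$, so this image contains $\Gamma$. Hence (3) holds for $\varphi_0$, and so for $\varphi$.

To bound the complexity, write $h$ on a stratum as
$$\one[\alpha\in\rad B_\sigma]-\frac13\sum_{0\neq\eta\in V/\langle\alpha\rangle}\one[\alpha,\eta\in\rad B_\sigma].$$
Each indicator is determined by pairing $\alpha$ and $\eta$ with a basis of $V$. It therefore involves at most $2n$ of the cochains $\gamma$, and factors through an extension of $L_c$ of degree at most $s^2$. There are at most $2^{|\Sigma|}s$ strata, and (4) follows.

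Finally, suppose that $\varphi(\Frob_q)>0$. Then $h(\sigma)>0$ for some Frobenius element $\sigma$ at $q$, so the radical of $\langle\,,\rangle_q$ is $\langle\alpha\rangle$. This radical is an extension of $2\Sha(E^q)[4]$ by $E^q(\Q)/2$, and the former group has even dimension because $\Sha(E^q)$ is finite. Hence $E^q(\Q)/2=\langle\alpha\rangle$. Thus the covering has a rational point, and $E^q$ has rank one. This proves (1).
\end{proof}

\section{Fibres with small Selmer group}\label{section selmer}
The goal of this section is the following quantitative form of (*).

\begin{prop}\label{prop family}
There are constants $C,T_0>1$ with the following property. Let $\ty$ be a soluble type, let $T\ge T_0$, and let $m\le T^{1/100}$ be a positive squarefree integer with no prime factor in $S$. Then there is a $\ty$-family $\U$ such that
\begin{enumerate}
\item $T^{1/2}\le|u|\le T$ for all $u\in\U$;
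\item every prime factor of $m$ is inert for all $u\in\U$;
\item $W(\U)\ge C^{-\nu(m)}(\log T)^{7/5}$.
\end{enumerate}
\end{prop}

\subsection{A bound for the leading coefficient}
Let $E/\Q$ be an elliptic curve of conductor $N_E$. Let $r$ be the order of $L(E,z)$ at $z=1$ and $L^*(E)$ its leading Taylor coefficient there. Write $-L'/L(E,z)=\sum\Lambda_E(n)n^{-z}$. Thus $\Lambda_E$ is supported on prime powers, $|\Lambda_E(p^k)|\le2p^{k/2}\log p$, $\Lambda_E(p)=a_p\log p$, and $\Lambda_E(p^2)=(a_p^2-2p)\log p$ if $p\nmid N_E$. For $y\ge3$ we put
$$\kappa=\frac1{\log y},\qquad \varpi(n)=\max\Big(0,\min\Big(1,\frac{\log(y^2/n)}{\log y}\Big)\Big),$$
and
$$P_0=\sum_{n>1}\frac{\Lambda_E(n)\varpi(n)}{n^{1+\kappa}\log n},\qquad P_1=\sum_{n>1}\frac{\Lambda_E(n)\varpi(n)}{n^{1+\kappa}},\qquad\Theta=1+\frac{\log N_E+|P_1|}{\log y}.$$
The next lemma follows the method of Selberg and Soundararajan \cite{So}, keeping track of the central zero.

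\begin{lemma}\label{lemma L}
We have $r\ll\Theta$ and $\log|L^*(E)|\le r\log\log y+P_0+O(\Theta)$, with absolute implied constants.
\end{lemma}
\begin{proof}
Write the non-trivial zeros as $1+it$, and put $\Phi=\sum_t\kappa/(\kappa^2+t^2)$, so that $r\le\kappa\Phi$. The completed function $\Xi(z)=(\sqrt{N_E}/2\pi)^z\Gamma(z)L(E,z)$ has the Hadamard product
\begin{equation}\label{hadamard}
\Xi(1+z)=\Xi^*\,z^r\prod_{t>0}(1+z^2/t^2).
\end{equation}
Its logarithmic derivative at $z=\kappa$ gives $\Phi=\frac12\log N_E+L'/L(E,1+\kappa)+O(1)$.

Selberg's identity \cite[\S14.20]{Ti}, obtained by integrating $L'/L(E,z+\zeta)(y^{2\zeta}-y^\zeta)\zeta^{-2}$ on a vertical line and moving the line to the left, reads
$$\frac{L'}{L}(E,z)+\sum_n\frac{\Lambda_E(n)\varpi(n)}{n^z}=\frac1{\log y}\sum_\rho\frac{y^{\rho-z}-y^{2(\rho-z)}}{(\rho-z)^2},$$
where $\rho$ runs through all the zeros. For real $z\ge1+\kappa$ the right-hand side is at most $y^{1-z}(2\Phi+O(1))$ in absolute value. Take $z=1+\kappa$. Since $2y^{-\kappa}<3/4$, we find $\Phi\ll\log N_E+|P_1|$. Hence $r\le\kappa\Phi\ll\Theta$.

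Integrating the identity from $1+\kappa$ to $\infty$ gives $\log|L(E,1+\kappa)|=P_0+O(\Theta)$. Finally, \eqref{hadamard} shows that $|\Xi^*|\le\kappa^{-r}|\Xi(1+\kappa)|$, which yields the second assertion.
\end{proof}

\subsection{Averaging over the fibres}
Fix a soluble type $\ty$ and $d$ of that type. For $v\in S$, the implicit function theorem gives a non-empty open subset of $\Pp^1(\Q_v)$ over which the fibres of $X^d$ are smooth and have $\Q_v$-points. We can therefore fix
\begin{itemize}
\item an integer $Q$ whose prime factors are the primes in $S$, and a primitive vector $u_\ty$ modulo $Q$;
\item a closed square $\mathcal B\subset[-1,1]^2$ on which $\Delta$ does not vanish, small enough for the dilates $2^j\mathcal B$ to be disjoint;
\end{itemize}
such that $C^d_u(\Q_v)\neq\emptyset$ for all $v\in S$ whenever $u\equiv u_\ty\bmod Q$ lies in a dilate of $\mathcal B$.

Let $T$ and $m$ be as in Proposition \ref{prop family}, and let $H$ be a power of $2$ with $T^{0.999}\le H\le T$. Choose a primitive vector modulo $m$ for which all the prime factors of $m$ are inert. Let $\mathcal A$ be the set of primitive vectors in $H\mathcal B$ which reduce to it modulo $m$ and to $u_\ty$ modulo $Q$. We give $\mathcal A$ the uniform probability measure. All the estimates below are uniform in $m$ and in the chosen vector.

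By M\"obius inversion, the number of primitive vectors of $H\mathcal B$ in a primitive residue class modulo any integer $n$ is
$$\mathrm{vol}(\mathcal B)\,\frac{H^2}{n^2}\prod_{p\nmid n}(1-p^{-2})+O(H\log H).$$
Hence $|\mathcal A|\asymp H^2/m^2\gg H^{1.97}$, and we have the following equidistribution property.
\begin{itemize}
\item[(E)] If $k\le H^{1/10}$ is prime to $mQ$, the probability that $u$ lies in a given set of primitive classes modulo $k$ differs from the proportion of such classes by $O(H^{-1/2})$.
\end{itemize}

\begin{lemma}\label{lemma BSD}
There are a constant $C_1>1$ and a finite set of odd primes $\mathcal P$ such that the following holds. Let $\delta>0$, and let $H$ be large in terms of $\delta$. Then there is $b\in\mathcal P$ such that, outside a set of probability $\delta$, every $u\in\mathcal A$ with $N(u)>H^{1/80}$ satisfies
$$|\Sel_2(E^b_u)|\ll_\delta C_1^{\nu(m)}\,H^2(\log H)^{-0.48}.$$
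\end{lemma}
\begin{proof}
We apply Lemma \ref{lemma L} to $E_u^b$, with $y=H^{1/40}$. The twist by $b$ serves to remove a possible bias in the numbers $A_p$. Let $\mathcal P$ consist of $10^7$ odd primes. By Mertens' theorem in arithmetic progressions,
$$\sum_{2<p\le y^2}\frac1p\Big(\frac1{|\mathcal P|}\sum_{b\in\mathcal P}\Big(\frac bp\Big)\Big)^2=\frac{\log\log H}{|\mathcal P|}+O(1).$$
As $|A_p|\le24$, the Cauchy--Schwarz inequality shows that for large $H$ some $b\in\mathcal P$ satisfies
\begin{equation}\label{choice b}
\sum_{p\notin S}\Big(\frac bp\Big)\frac{A_p\varpi(p)}{p^{1+\kappa}}\le0.01\log\log H.
\end{equation}

The powers of the primes dividing $bmQ$ contribute $O(1+\nu(m))$ to $P_0$ and to $P_1$. For any other prime $p\le y^2$, the contribution of its powers to $P_0$ depends only on $u$ modulo $p$ and is $O(p^{-1/2})$. By Lemma \ref{lemma S}(4), and since $p$ divides $\Delta(u)$ for a proportion $O(1/p)$ of the classes, its mean on the primitive classes is
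$$\Big(\frac bp\Big)\frac{A_p\varpi(p)}{p^{1+\kappa}}-\frac{\varpi(p^2)}{2p^{1+2\kappa}}+O(p^{-3/2}).$$
By (E), the contributions of two different primes have covariance $O(H^{-1/2})$, and there are at most $H^{1/10}$ pairs of primes. The sum of all these contributions thus has variance $O(\log\log H)$, and by \eqref{choice b} its mean is at most $-0.49\log\log H+O(1+\nu(m))$. By Chebyshev's inequality,
$$P_0\le-0.48\log\log H+O(1+\nu(m))$$
with probability $1-o(1)$.

In the same way, the contribution of $p\nmid bmQ$ to $P_1$ is $O(p^{-1/2}\log p)$, with mean $O(p^{-1}\log p)$ on the primitive classes. Hence $|P_1|$ has mean $O(\log H)$. The conductor of $E_u^b$ is $O(H^{24})$, so $\Theta$ has bounded mean. Outside a set of probability $\delta$ we therefore have
\begin{equation}\label{L bound}
r\ll_\delta1,\qquad|L^*(E_u^b)|\ll_\delta C_1^{\nu(m)}(\log H)^{r-0.48}.
\end{equation}

We now bound from below the period and the regulator. The equation $y^2=x^3-27b^2I(u)x-27b^3J(u)$ is integral, so the real period of $E_u^b$ is at least the integral of $|dx/2y|$ over the real points. Since $I$ and $J$ have degree $8$ and $12$, this integral is $H^{-2}$ times its value at $u/H\in\mathcal B$. Hence the period is $\gg H^{-2}$.

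If $N(u)>H^{1/80}$, the conductor of $E_u^b$ is at least $H^{1/80}$ and its minimal discriminant is $O(H^{24})$, so its Szpiro ratio is bounded. By Hindry and Silverman \cite{HiS}, on curves of bounded Szpiro ratio the canonical height of a point of infinite order is at least a constant times the logarithm of the minimal discriminant. Here it is thus $\gg\log H$. As $r$ is bounded, Minkowski's theorem shows that the regulator is $\gg_\delta(\log H)^r$.

Torsion is bounded and Tamagawa numbers are at least $1$. The Birch and Swinnerton-Dyer formula and \eqref{L bound} now give $|\Sha(E_u^b)|\ll_\delta C_1^{\nu(m)}H^2(\log H)^{-0.48}$. We conclude because $|\Sel_2(E_u^b)|\le2^{r+2}|\Sha(E_u^b)|$.
\end{proof}

\begin{rmk}
The negative power of $\log H$ comes from the squares of the primes, as in the work of Radziwi{\l}{\l} and Soundararajan \cite{RS}. It is not needed for the divergence of (*), but we shall need it for Theorem \ref{main}(1).
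\end{rmk}

\subsection{Separating the fibres}
We still have to make $D$ and $N$ injective. As in \cite{DZ}, one would like to separate the fibres by their large ramified primes, but we cannot exclude that $\Delta(u)$ usually has a very large square factor. The way out is that in this case the cubic field has small discriminant, so that Lemma \ref{lemma general} is stronger than Lemma \ref{lemma BSD}.

Let $\mu(u)$ be the number of primitive $u'$ with $|u'|\le T$ and $D(u)\mid\Delta(u')$.

\begin{lemma}\label{lemma good}
For $T$ large, at least a proportion $10^{-4}$ of the vectors $u\in\mathcal A$ are general and satisfy $D(u)>1$ and
\begin{equation}\label{good}
s(u)\mu(u)\ll C_1^{\nu(m)}\,H^2(\log H)^{-0.48}.
\end{equation}
\end{lemma}
\begin{proof}
Consider the following conditions on $u\in\mathcal A$, for suitable constants $\delta_1,C_2>0$.
\begin{itemize}
\item[(a)] Some prime in $(H^{1/80},H^{1/40}]$ divides $\Delta(u)$ exactly once.
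\item[(b)] The product of the primes $p\le H^{\delta_1}$ that divide $N(u)$ is at most $H^{1/2}$.
\item[(c)] There are at most $C_2$ primes $p\notin S$ with $p^2\mid\Delta(u)$.
\item[(d)] The vector $u$ is general.
\item[(e)] The vector $u$ lies outside the set excluded in Lemma \ref{lemma BSD}, with $\delta=10^{-5}$.
\end{itemize}
For $p\notin S$ let $\rho(p)\le24$ be the number of zeros of $\Delta$ in $\Pp^1(\F_p)$. Among the primitive classes, the proportion with $p\mid\Delta(u)$ is $\rho(p)/(p+1)$, and the proportion with $p^2\mid\Delta(u)$ is $\rho(p)/(p^2+p)$. The prime factors of $m$ are smaller than $H^{1/80}$ and never divide $\Delta(u)$.

By (E) and the prime ideal theorem, the mean number of primes as in (a) is at least $\log2-o(1)$. There are never more than $2000$ of them, so (a) has probability at least $1/4000$. The logarithm of the product in (b) has mean at most $24\delta_1\log H+O(1)$. The number of primes in (c) has bounded mean, since only boundedly many of them can exceed $H^{1/40}$. Taking $\delta_1$ small and $C_2$ large, and using Lemma \ref{lemma general}, we see that each of (b)--(e) fails with probability at most $10^{-5}$. It remains to prove \eqref{good} when all five conditions hold. Note that (a) gives $D(u)>H^{1/80}$.

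Let $D'$ be a divisor of $D(u)$. A vector counted by $\mu(u)$ reduces to one of at most $24^{\nu(D')}$ points of $\Pp^1(\Z/D')$. Two non-proportional vectors that reduce to the same point have determinant at least $D'$ in absolute value, so the angle between them is $\gg D'/T^2$. Hence
\begin{equation}\label{mu}
\mu(u)\ll24^{\nu(D')}(1+T^2/D').
\end{equation}

Suppose first that $D(u)\le H^3$. We take $D'=D(u)$ and use Lemma \ref{lemma general}. Since $T^2\le H^{2.003}$, we obtain
$$s(u)\mu(u)\ll_\epsilon H^\epsilon\big(D(u)^{1/2}+T^2D(u)^{-1/2}\big)\ll H^{1.999}.$$

Suppose now that $D(u)>H^3$. Let $D'$ be the product of its prime factors larger than $H^{\delta_1}$. Then $\nu(D')$ is bounded, and $D'>H^{5/2}>T^2$ by (b). Hence $\mu(u)\ll1$ by \eqref{mu}. Let $b$ be as in Lemma \ref{lemma BSD}. The elements of $U_u$ which are locally trivial at the places of $S$, at $b$ and at the primes in (c) belong to $\Sel_2(E_u^b)$, and they form a subgroup of bounded index in $U_u$. Thus $s(u)\ll|\Sel_2(E_u^b)|$, and \eqref{good} follows from (e).
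\end{proof}

\begin{proof}[Proof of Proposition \ref{prop family}]
Let $\mathcal V$ be the union of the sets of vectors given by Lemma \ref{lemma good}, for all choices of $H$ and of the vector modulo $m$. There are $\gg\log T$ choices of $H$, and by Lemma \ref{lemma S}(2) there are $\gg4^{-\nu(m)}m^2$ choices of the vector. The corresponding sets $\mathcal A$ are disjoint, so
$$\sum_{u\in\mathcal V}\frac1{s(u)\mu(u)}\gg(4C_1)^{-\nu(m)}(\log T)^{1.48}.$$
Order $\mathcal V$ at random, and keep $u$ if it comes first among the $u'\in\mathcal V$ with $D(u')=D(u)$ or $N(u')=N(u)$. There are at most $\mu(u)$ such vectors, so $u$ is kept with probability at least $1/\mu(u)$. The vectors kept form a $\ty$-family, whose expected weight is at least the sum above. For $T$ large this proves the proposition, with $C=4C_1$.
\end{proof}

\section{Counting twists and applications}\label{section counting}
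We now put together the results of the last two sections.

\subsection{Varying one prime}
\begin{prop}\label{prop one prime}
Let $\U$ be a $\ty$-family of weight $W\ge1$, with $|u|\le T$ for all $u\in\U$, where $T\ge2$. Let $m$ be a squarefree integer whose prime factors outside $S$ are inert for all $u\in\U$. For $Y\ge2$, the number of primes $q\le Y$ such that $mq$ has type $\ty$ and $C_u^{mq}(\Q)$ is finite for every $u\in\U$ is
$$\ll\frac{Y}{W\log Y}+(2^{\nu(m)}T)^{O(1)}\sqrt Y\log|mY|.$$
\end{prop}
\begin{proof}
For $q\notin S$, the condition that $mq$ has type $\ty$ means that $\Frob_q$ lies in a set $A\subset G_\Q$ which is either empty or a coset of $G_{L_S}$. We may assume that $A$ is not empty. For $u\in\U$ we apply Section \ref{section CT} to
$$E=E_u^m,\qquad\alpha=\alpha_u,\qquad\Sigma_u=S\cup\{p\colon p\mid mN(u)\}.$$

Let $c$ be the class of a prime $q\notin\Sigma_u$ with $\Frob_q\in A$. Then $\alpha_u\in V_c$. Indeed, the local condition holds at $v\in S$ by the definition of a $\ty$-family, at the other primes not dividing $m$ by Lemma \ref{lemma S}(3), and at the remaining ones because $\Ho^1(\Q_p,M_u)=0$. Moreover $V_c\subset U_u$, because the Kummer image is unramified at the primes of type $\mathrm I_1$. Hence $|V_c|\le s(u)$.

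Next we compute the root number of $E_u^{mq}$ for such primes $q$. Its local factors at the places of $S$ do not depend on $q$. At a prime $p\notin S$ dividing $mq$ the factor is $(\frac{-1}p)$, and for $p=q$ this is constant on $A$. At a prime $p\mid N(u)$ the reduction is multiplicative, and the factor is $(\frac qp)$ times a sign independent of $q$. Thus the root number is $\varepsilon_u\chi_u(\Frob_q)$, where $\varepsilon_u=\pm1$ and $\chi_u$ is the quadratic character of conductor $N(u)$.

We can therefore apply Proposition \ref{prop phi}, with $s=s(u)$, to the set of classes whose indicator function is
$$g_u=\one_A\cdot(1-\varepsilon_u\chi_u)/2.$$
Let $\varphi_u$ and $\Omega_u$ be the resulting function and field. The integers $N(u)$ are distinct, greater than $1$ and prime to $S$. Hence $\chi_u$ has mean zero on $A$, and so has $\chi_u\chi_{u'}$ for $u\neq u'$.

Let $u\neq u'$ and put $\Omega'=\Omega_{u'}L_{\Sigma_u}$. The group $\Gal(\Omega'/K_{u'})$ is a normal $2$-subgroup of $\Gal(\Omega'/\Q)$, so it has trivial image in every quotient isomorphic to $S_3$. As $K_u\neq K_{u'}$, it follows that $\Omega'$ does not contain $K_u$. We apply Proposition \ref{prop phi}(3) to $\varphi_u$ and $\Omega'$, and then to $\varphi_{u'}$ and $L_{\Sigma_u}L_{\Sigma_{u'}}$, and obtain
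$$\Ex(\varphi_u\varphi_{u'})=\Ex(g_u\varphi_{u'})=\Ex(g_ug_{u'})=\tfrac14\Ex(\one_A).$$
Likewise $\Ex(\varphi_u)=\frac12\Ex(\one_A)$.

Put $Z=\sum_{u\in\U}\varphi_u/s(u)$, which vanishes outside $A$, and $\Psi=(Z-\frac12W\one_A)^2$. The terms with $u\ne u'$ cancel in $\Ex(\Psi)$, and we find
$$\Ex(\Psi)\le\sum_{u\in\U}\frac{\Ex(\varphi_u^2)}{s(u)^2}\ll W.$$
Let $\Sigma$ be the union of the sets $\Sigma_u$. If $q\notin\Sigma$ is one of the primes to be counted, then $Z(\Frob_q)\le0$ by Proposition \ref{prop phi}(1), so that $\Psi(\Frob_q)\ge W^2/4$. We have $|\U|\ll T^2$ and $s(u)\ll T^{13}$. Hence $\Psi$ has complexity at most $(2^{\nu(m)}T)^{O(1)}$ with respect to $\Sigma$, and $\sum_{p\in\Sigma}\log p\ll T^3+\log|m|$. The proposition follows from \eqref{chebotarev} applied to $\Psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
There are finitely many types, so we fix a soluble one. Let $T=R^{\delta}$ with $\delta>0$ a small constant. Proposition \ref{prop family}, applied to the part of $|m|$ prime to $S$, gives a family of weight $\gg_m(\log R)^{7/5}$. We conclude by Proposition \ref{prop one prime} with $Y=R$.
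\end{proof}

\subsection{All the quadratic twists}
A typical $d$ has about $\log\log|d|$ prime factors, and each of them is inert for only a third of the fibres. We show that the families of Proposition \ref{prop family} are heavy enough to bear this loss.

\begin{proof}[Proof of Theorem \ref{main}(1)]
Fix a soluble type $\ty$, let $R$ be large, and put
$$\ell=\log\log R,\qquad y=(\log R)^{20},\qquad T=\exp\big((\log R)^{0.9}\big).$$
Let $d$ be squarefree with $|d|\le R$. After discarding $o(R)$ values of $d$, we can assume that its largest prime factor $q$ is at least $\exp((\log R)^{0.95})$. Write $d=mnq$, where $m$ is the product of the sign of $d$ and of its prime factors up to $y$. By the Hardy--Ramanujan theorem, and since $\nu(m)$ has mean $O(\log\ell)$, we can also assume that
$$\nu(n)\le1.1\,\ell,\qquad\nu(m)\le\sqrt\ell.$$
In particular $|m|\le T^{1/100}$. We shall use twice that the number of triples $(m,n,q)$ with $|mnq|\le R$, where now $q$ is an arbitrary prime, is $O(R\ell)$.

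For each $m$, let $\U_m$ be the family given by Proposition \ref{prop family} for the part of $|m|$ prime to $S$, and let $W_m$ be its weight. Since $0.9\cdot\frac75-1.1\log3>0.05$, we have
\begin{equation}\label{room}
3^{-k}W_m\ge2(\log R)^{0.04}\qquad\text{for }k\le1.1\,\ell.
\end{equation}
Let $\U_{m,n}$ be the set of $u\in\U_m$ for which all the prime factors of $n$ are inert, and let $W_{m,n}$ be its weight. We call the pair $(m,n)$ \emph{light} if $W_{m,n}<\frac123^{-\nu(n)}W_m$.

\smallskip\noindent\textbf{Claim:} the number of $d$ for which $(m,n)$ is light is $o(R)$.

Fix $m$, $q$ and $k\le1.1\,\ell$, and put $R'=R/|mq|$. Let $\mathcal N$ be the set of integers $n=p_1\cdots p_k\le R'$ with primes $y<p_1<\dots<p_k$. Given $u,u'\in\U_m$, let $\psi$ be the indicator function of the primes that are inert for both. Put $\beta=1/3$ if $u=u'$ and $\beta=1/9$ otherwise. In the second case $K_u\cap K_{u'}=\Q$, so in both cases \eqref{chebotarev} gives
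$$\sum_{p\le t}(\psi(p)-\beta)\ll\sqrt t\log R\qquad(t\le R).$$
Write
$$\psi(p_1)\cdots\psi(p_k)-\beta^k=\sum_{j=1}^k\beta^{k-j}\,\psi(p_1)\cdots\psi(p_{j-1})\,(\psi(p_j)-\beta),$$
and sum the $j$-th term over $p_j$ first. If the other primes have product $a$, then $p_j$ runs through the primes in an interval contained in $(y,R'/a]$, and the sum over $p_j$ is $O\big((R'/a)y^{-1/2}\log R\big)$. Summing over $a$ and $j$ we get
$$\sum_{n\in\mathcal N}\ \prod_{p\mid n}\psi(p)=\beta^k|\mathcal N|+O\big(R'\ell(\log R)^{-8}\big).$$
We expand the square and use $s(u)\ge1$ for the terms with $u=u'$, and obtain
$$\sum_{n\in\mathcal N}\big(W_{m,n}-3^{-k}W_m\big)^2\ll3^{-k}W_m|\mathcal N|+W_m^2R'\ell(\log R)^{-8}.$$
By \eqref{room}, and since $9^k\le(\log R)^{2.5}$, the number of $n\in\mathcal N$ such that $(m,n)$ is light is
$$\ll|\mathcal N|(\log R)^{-0.04}+R'(\log R)^{-5}.$$
The sum of this over $m$, $q$ and $k$ is $O(R\ell(\log R)^{-0.04})$, which proves the claim.

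\smallskip
Suppose now that $(m,n)$ comes from one of our $d$ and is not light. Then $W_{m,n}\ge(\log R)^{0.04}$, and $Y=R/|mn|$ is at least $\exp((\log R)^{0.95})$. We apply Proposition \ref{prop one prime} to the family $\U_{m,n}$ and to the integer $mn$. The second term in its bound is $O(Y^{2/3})$. Hence the primes $q\le Y$ such that $mnq$ is exceptional of type $\ty$ form a proportion $O((\log R)^{-0.04})$ of all the primes up to $Y$. Summing over $(m,n)$ we get $O(R\ell(\log R)^{-0.04})=o(R)$ further exceptional values of $d$.
\end{proof}

\subsection{Applications to density}
It remains to prove the last assertion of Theorem \ref{main} and Corollary \ref{density}. All the fibres used above have $|u|\ge T^{1/2}$, and $T\to\infty$ with $R$. The last assertion of the theorem thus follows from the next lemma, which is the usual argument with two fibrations.

\begin{lemma}
Let $e=0$. There is a finite set of vectors, independent of $d$, such that if $u$ lies outside it and $C_u^d(\Q)$ is infinite, then $X^d(\Q)$ is Zariski dense.
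\end{lemma}
\begin{proof}
The coordinates $(x_0:x_1)$ define a second genus one fibration $\pi\colon X^d\to\Pp^1$. By the proof of Lemma \ref{lemma general}, no component of the curve $w=0$ lies in a fibre of $\pi$. So for all but finitely many $u$, the curve $C=C_u^d$ is smooth and its four points with $w=0$ lie on smooth fibres of $\pi$.

Let $\iota$ be the involution $w\mapsto-w$, which preserves the fibres of $\pi$. The map $P\mapsto[P-\iota P]$ is a non-zero section of the pullback to $C$ of the Jacobian fibration of $\pi$. It meets the zero section at a point of good reduction, so it is not torsion. By Mazur's bound on rational torsion, it has infinite order at all but finitely many $P\in C(\Q)$. Hence infinitely many fibres of $\pi$ have infinitely many rational points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{density}]
The squarefree integers of a given type have positive rational density among all squarefree integers. The type of any non-zero value of $F$ is soluble. We conclude by Theorem \ref{main}(1).
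\end{proof}

\begin{rmk}
The leading coefficient formula and the Riemann hypothesis for elliptic curves are used only in Lemmas \ref{lemma L} and \ref{lemma BSD}. Both can be replaced by the assumption that $|\Cl(k)[2]|\ll|\mathrm{disc}\,k|^{\vartheta}$ for all cubic fields $k$ and some $\vartheta<1/12$. Indeed, \eqref{class group} then gives $s(u)\ll_\epsilon H^{24\vartheta+\epsilon}$, which suffices in the last case of Lemma \ref{lemma good}. Section \ref{section CT} needs only the finiteness of Tate--Shafarevich groups, since the parity of the $2$-Selmer rank is given by the root number by a theorem of Monsky \cite{Mon}.
\end{rmk}

\end{document}
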